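# Reflected Brownian motion beyond the semimartingale regime: well-posedness and diffusion limits in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Atar and Budhiraja proved that certain nearest-neighbour walks in the quarter plane converge to a reflected Brownian motion (RBM) that is not a semimartingale. They left higher dimensions open, because the submartingale problem for the limit was not known to be well posed. We settle that problem for generic reflection directions in every simple polyhedral cone. Uniqueness always holds, and existence holds exactly when an exponent attached to each face is less than 2. We then prove an invariance principle in every dimension, for general bounded jumps and any nondegenerate covariance. It yields heavy traffic limits, under a sharp condition, for coupled processors and for processor sharing with parallelization slowdown.

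## 1. Introduction

The best previous results known to us are the following.

* **Planar wedges.** Varadhan and Williams [VW] proved that the submartingale problem is well posed exactly when an explicit parameter $\alpha$ is less than 2. Drift was added in [LLR]. Atar and Budhiraja [AB] proved convergence of nearest-neighbour walks in $\mathbb Z_+^2$ with diagonal covariance in the non-semimartingale range $1<\alpha<2$. Some special lattice walks in wedges were treated earlier [Du, Ka].
* **Semimartingale RBM.** Under the completely-$\mathcal S$ condition and its polyhedral analogue, well-posedness [TW, DW] and invariance principles [W2, KaW] hold in all dimensions.
* **Other cases in higher dimension.** Well-posedness is known when there is a Lipschitz extended Skorokhod map [Ra], which covers processor sharing without slowdown [RR]. It is also known for cones and domains with a single singular point [KwW, CK], and for skew-symmetric data, where edges are never hit [W1]. A general submartingale problem is formulated in [KR2].

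Well-posedness in a polyhedral cone whose reflection vectors merely point inward, even in $\mathbb R_+^3$, is stated as an open problem in [AB]. We prove three results.

1. Theorem 1 gives a necessary and sufficient condition for well-posedness. In the orthant it covers every reflection matrix with positive diagonal and nonzero proper principal minors.
2. Theorem 2 extends the main theorem of [AB] to every dimension, to general bounded jumps, and to all values of the vertex exponent.
3. Theorem 3 treats the two queueing models of [AB] with any number of queues. Two new phenomena occur for $d\ge3$: the limit can be absorbed at the origin, and a continuous limit can fail to exist.

We do not treat the exceptional directions for which no reflection system (defined below) exists, and we do not identify discontinuous limits.

Several ideas are borrowed. Induction on dimension is used in [TW, DW]. Deducing uniqueness from a ratio limit at the vertex goes back to [VW, KwW]. We obtain that limit from a Harnack inequality, proved by the classical iteration behind Carleson estimates (cf. [CFMS]). From [AB] we take the comparison of the scales $r^\alpha$ and $r^2$, tightness by localization away from the vertex, and the removal of drift by a change of measure.

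## 2. Results

### Reflected Brownian motion in a cone

Let $S=\{x\in\mathbb R^d:n_i\cdot x\ge0\text{ for all }i\}$ be a polyhedral cone with nonempty interior $S^\circ$, containing no line. The $n_i$ are the unit inward normals of the facets $F_i$. Both $\{0\}$ and $S$ count as faces. Let $F(x)$ be the smallest face containing $x$, and put
$$U_F=\{x\in S:F(x)\supset F\}.$$
This is $S$ with the facets not containing $F$ removed.

A **reflection system** is a family of subspaces $D_F$, indexed by the faces, such that
$$\mathbb R^d=D_F\oplus\operatorname{span}F,\qquad D_G\subset D_F\ \text{ if }G\supset F .$$
Thus $D_S=\{0\}$, $D_{\{0\}}=\mathbb R^d$, and $D_{F_i}=\mathbb Rv_i$ with $v_i\cdot n_i>0$. Let $\pi_F$ be the projection onto $\operatorname{span}F$ along $D_F$.

Call $S$ *simple* if each nonzero face lies in exactly as many facets as its codimension. Orthants and all cones with $d\le3$ are simple. In a simple cone, suppose that $\det(n_i\cdot v_j)_{F_i,F_j\supset F}\neq0$ for each face $F\ne\{0\}$. Then the $v_i$ determine a unique reflection system, with $D_F=\operatorname{span}\{v_i:F_i\supset F\}$ for $F\neq\{0\}$. This condition excludes only a proper algebraic set of directions. In the orthant it says that the proper principal minors of $R=(v_1,\dots,v_d)$ are nonzero.

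Fix a reflection system, a drift $b$ and a positive definite covariance $\Gamma$. Put $\mathcal L=\frac12\operatorname{tr}(\Gamma\nabla^2)+b\cdot\nabla$.

**Definition 1.** Let $W$ be a $(b,\Gamma)$-Brownian motion from $0$ with respect to some filtration, and let $X$ be continuous, adapted and $S$-valued. The pair $(X,W)$ is an **RBM** if almost surely:

* **(R1)** for each face $F$, $\pi_F(X-W)$ is constant on every time interval on which $X$ stays in $U_F$;
* **(R2)** $X$ spends zero Lebesgue time in $\partial S$.

It is a **local RBM** if (R1) holds and $X$ spends zero time in $\partial S\setminus\{0\}$. It is an **absorbed RBM** if it is a local RBM and $X$ stays at $0$ after its hitting time $\tau_0$ of $0$. Uniqueness in law always refers to the pair.

Condition (R1) is a linear relaxation of the extended Skorokhod problem [Ra].

**Definition 2.** Let $\Sigma$ be the union of the faces of codimension at least 2. A *test function* is an $f\in C_b^2(S)$ such that $v_i\cdot\nabla f\ge0$ on each $F_i$, and each $x\in\Sigma$ has a neighbourhood in $S$ on which $\nabla f\perp D_{F(x)}$. A law on $C([0,\infty),S)$ solves the **submartingale problem** from $x$ if $X_0=x$, $X$ spends zero time in $\Sigma$, and $f(X_t)-\int_0^t\mathcal Lf(X_s)\,ds$ is a submartingale for every test function.

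For $d=2$ this is the problem of [VW, AB]. In the orthant, when only the vertex violates the completely-$\mathcal S$ condition, $\Sigma$ may be replaced by $\{0\}$ as in [KR2]; see Lemma 12.

Write $y^F$ for the orthogonal projection of $y$ onto $F^\perp$. The projected cone $S^F$ has faces $G^F$ for $G\supset F$. We give it the reflection system $(D_G^F)$ and the projected covariance.

For $F\neq S$, the **exponent** $\alpha_F$ is the number $\alpha$ that Theorem 1(a) assigns to $S^F$. It is defined recursively, provided $\alpha_G<2$ whenever $F\subsetneq G\subsetneq S$. Facets have exponent 1. Throughout, $\sigma_r$ is the first time the process under consideration has norm at least $r$.

**Theorem 1.**

(a) Suppose $\alpha_F<2$ for all faces other than $\{0\}$ and $S$. From every point there is an absorbed RBM, unique in law. There are $\alpha\in[0,\infty)$ and $H<\infty$ such that, for $b=0$,
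$$H^{-1}(|x|/r)^\alpha\le P_x(\sigma_r<\infty)\le H(|x|/r)^\alpha,\qquad 0<2|x|\le r.\tag{1}$$

(b) If $\alpha_F<2$ for all $F\ne S$, then from every point there is an RBM, unique in law, and $X$ is strong Markov. Otherwise there is no RBM from any starting point.

(c) The solutions of the submartingale problem are exactly the laws of $X$ for RBMs $(X,W)$.

(d) For an RBM, $X-W$ has zero quadratic variation. If $d\ge2$ and $1\le\alpha<2$, the RBM started at $0$ is not a semimartingale.

In the plane, $\alpha$ is the positive part of the parameter of [VW]. Earlier results of type (d) are in [KR1, LRZ].

### The invariance principle

Now let $S=\mathbb R_+^d$. Index the face $\{x\in S:x_i=0\text{ for }i\in I\}$ by $I\subset[d]=\{1,\dots,d\}$. Put $\iota(x)=\{i:x_i=0\}$ and $x_I=(x_i)_{i\in I}$.

Let $\xi$ be a Markov chain on $\mathbb Z_+^d$ that jumps from $x$ to $x+z$ at rate $q_{\iota(x)}(z)$, where $z$ ranges over a finite set. Put $m_I=\sum_zq_I(z)z$. Assume that $m_\emptyset=0$ and that $\Gamma=\sum_zq_\emptyset(z)zz^T$ is positive definite.

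The **$I$-chain** is the chain on $\mathbb Z_+^I$ which, when its set of zero coordinates is $J\subset I$, jumps by $z_I$ at rate $q_J(z)$. It describes $\xi_I$ while $\xi\in U_I$.

Let $X^n$ be chains of the same kind, with rates $q_I^n(z)$ that vanish when $q_I(z)$ does, and suppose
$$q^n_I(z)=nq_I(z)+O(\sqrt n),\qquad n^{-1/2}\sum_zq^n_\emptyset(z)z\to b,\qquad n^{-1/2}X^n_0\to x .$$

**Theorem 2.** Assume that no $I$-chain, $\emptyset\ne I\subset[d]$, has a nonempty finite closed set of states. Assume there is a reflection system such that, for every $\emptyset\ne I\subsetneq[d]$,
$$\alpha_I<2,\qquad\text{and if }\alpha_I\ge1\text{ then }m_J\in D_I\text{ for all }J\subset I.\tag{2}$$
Then $n^{-1/2}X^n$ converges in law in $D([0,\infty),S)$. The limit is the RBM from $x$ if $\alpha<2$, and the absorbed RBM from $x$ if $\alpha\ge2$.

For $I=\{i\}$, condition (2) says that $v_i$ is a multiple of $m_{\{i\}}$. So for $d=2$ the theorem covers every such walk with inward boundary drifts and no finite trap.

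### Queues

Consider $d\ge2$ queues with arrival rates $q_I(e_j)=\lambda_j>0$ and service rates $q_I(-e_j)=\mu_j(I)>0$ for $j\notin I$. Assume $\mu_j(\emptyset)=\lambda_j$ and $\mu_j(\{i\})\ge\lambda_j$. Define
$$Q_{ii}=0,\qquad Q_{ji}=\frac{\mu_j(\{i\})-\lambda_j}{\lambda_i}\quad(j\neq i).$$
Then $\Gamma=2\operatorname{diag}\lambda$, and the vectors $v_i=m_{\{i\}}$ are the columns of $R=(\mathrm{Id}-Q)\operatorname{diag}\lambda$. Write $Q_I$ for a principal submatrix and $\rho$ for the spectral radius.

**Theorem 3.**

(a) If $\rho(Q_I)<1$ for all $\emptyset\ne I\subsetneq[d]$, then Theorem 2 applies. If also $\rho(Q)\ge1$, then $\alpha\ge1$.

(b) Suppose $\mu_j(J)>\lambda_j$ for all nonempty $J\not\ni j$, and $\rho(Q_I)\ge1$ for some $I\subsetneq[d]$. Then, for some initial point $x$, no subsequence of $n^{-1/2}X^n$ converges to a continuous process.

(c) Suppose $\mu_j(\{i\})=\lambda_j/(1-\beta_i)$ with $\beta_i\in(0,1)$. Then $\rho(Q)\geq1$ if and only if $\sum_i\beta_i\ge1$, and the first hypothesis of (a) is equivalent to
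$$\sum_{i\ne j}\beta_i<1\quad\text{for every }j.\tag{3}$$
Under (3) we have $\alpha<2$, so the limit is an RBM.

(d) Let $d=3$, $\lambda_j=1$ and $v_i=e_i-9e_{i+1}$, with indices mod 3. Then (a) applies and $\alpha\ge2$. So the submartingale problem has no solution, and the limit of the queues is absorbed at the origin.

For $d=2$, every model of [AB] has the form (c), and (3) is automatic. Thus Theorem 3 contains the main theorem of [AB]. Part (d) contrasts with the quadrant, where for diagonal covariance a solution always exists.

In processor sharing with slowdown, a server divides its capacity among the nonempty queues in proportion to weights $\phi_j>0$, with $\sum\phi_j=1$. Its speed is $c_I\ge c_\emptyset=1$ when the set of empty queues is $I$. At critical load,
$$\mu_j(I)=\frac{\lambda_jc_I}{1-\sum_{i\in I}\phi_i},\qquad \beta_i=1-\frac{1-\phi_i}{c_{\{i\}}}\ge\phi_i .$$
Hence a continuous limit exists for all initial points if and only if (3) holds, and it is then an RBM with $1\le\alpha<2$. For equal weights and $c_{\{i\}}=c$, condition (3) reads $d(d-2)c<(d-1)^2$.

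## 3. Preliminaries

Constants $c,C\in(0,\infty)$ may change from line to line. Since (R1) and (R2) are pathwise conditions, Girsanov's theorem on the canonical space of $(X,W)$ reduces existence and uniqueness to $b=0$. **We take $b=0$ in Sections 3–5.**

Each class of laws in Definition 1 is Borel. Each is stable under conditioning and shifting at a stopping time, and under concatenation at a stopping time. We use the standard consequences [SV, Chapter 6]:

* Uniqueness of one-dimensional marginals from every point implies uniqueness of the law.
* If there is exactly one law from every point, the family is Borel and strong Markov, and solutions up to a stopping time are unique. By Brownian scaling the family is also scale invariant.

**Lemma 1.** Let $x,w$ be continuous paths, with $x$ taking values in $U_F$. Then $(x,w)$ satisfies (R1) if and only if $\pi_F(x-w)$ is constant and $(x^F,w^F)$ satisfies (R1) in $S^F$. In that case
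$$x_t-x_s=\pi_F(w_t-w_s)+(\mathrm{Id}-\pi_F)(x^F_t-x^F_s).\tag{4}$$
Also, $x_t\in\partial S$ if and only if $x_t^F\in\partial S^F$.

*Proof.* Let $G'$ be the smallest face containing $F\cup G$. Then $U_F\cap U_G=U_{G'}$ and $D_{G'}\subset D_G$. So only faces $G\supset F$ matter in (R1).

For these faces, $x_t\in U_G$ if and only if $x_t^F\in U_{G^F}$. The map $y\mapsto y^F$ is injective on $D_F\supset D_G$. Hence, for $y\in D_F$, we have $y\in D_G$ if and only if $y^F\in D_G^F$. This proves the equivalence, and $G=S$ gives the last assertion. Formula (4) follows from $y=\pi_Fy+(\mathrm{Id}-\pi_F)y^F$. ∎

The function $\max_{F\ne\{0\}}\min_{F_i\not\supset F}n_i\cdot x$ is continuous and positive on $S\cap\{|x|=1\}$. So there are $c_0\in(0,1/2)$ and a Borel choice of faces $F_x\ne\{0\}$ such that
$$n_i\cdot x>c_0|x|\qquad\text{whenever }x\in S\setminus\{0\}\text{ and }F_i\not\supset F_x.\tag{5}$$

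**Lemma 2.** If continuous paths $(x,w)$ satisfy (R1) on a compact interval, then $\operatorname{osc}x\le C\operatorname{osc}w$ on that interval.

*Proof.* Use induction on the dimension, the case of dimension 0 being trivial. By (4), the bound holds with some constant $C_1$ on intervals where $x$ stays in a single $U_F$ with $F\ne\{0\}$.

Let $|x|$ be maximal at time $u$. If $c_0|x_u|>C_1\operatorname{osc}w$, then by (5) the path cannot reach distance $c_0|x_u|$ from $x_u$, either before or after $u$. It therefore stays in $U_{F_{x_u}}$, and the bound holds. Otherwise $\operatorname{osc}x\le2|x_u|\le(2C_1/c_0)\operatorname{osc}w$. ∎

Let $\delta(x)=\min_in_i\cdot x$ be the distance to $\partial S$. For a Markov process $\xi$ on a subset of $S$, put $\theta_r=\inf\{t:|\xi_t-\xi_0|\ge r\}$. We use three conditions.

**(M1)** $\ \lim_{t\downarrow0}\limsup_{r\to\infty}\sup_xP_x(\theta_r\le tr^2)=0$.

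**(M2)** There is $p>0$ such that, for all large $r$ and all $x$,
$$E_x\int_0^{r^2}1\{\delta(\xi_t)\ge pr\}\,dt\ge pr^2 .$$

**(M2′)** There is $p>0$ such that, for all large $r$ and all $|x|\ge r$,
$$E_x\int_0^{r^2\wedge\theta_{r/2}}1\{\delta(\xi_t)\ge pr\}\,dt\ge pr^2 .$$

For a scale-invariant process, "all large $r$" is the same as "all $r>0$".

**Lemma 3.** Let $\xi$ satisfy (M1). Suppose that for each $F\neq\{0\}$ we are given a Markov process in $S^F$ satisfying (M2). Suppose that, for all large $|x|$ and $F=F_x$, the process $\xi^F$ under $P_x$ evolves as that process up to time $\theta_{c_0|x|}$. Then $\xi$ satisfies (M2′).

*Proof.* Take a common $p$ in (M2). Choose $\eta\in(0,c_0/2]$ with $\sup_xP_x(\theta_{c_0r/2}\le\eta^2r^2)\le p/2$ for large $r$. Let $|x|\ge r$. Before $\theta_{c_0r/2}$, we have $n_i\cdot\xi_t\ge c_0r/2$ for all $F_i\not\supset F_x$. So (M2) at scale $\eta r$ gives
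$$E_x\int_0^{\eta^2r^2\wedge\theta_{c_0r/2}}1\{\delta(\xi_t)\ge p\eta r\}\,dt\ge p\eta^2r^2/2 .\qquad∎$$

Call a cone, with its data, **good** if from every point there is exactly one RBM law, and this RBM satisfies (M2). The zero-dimensional cone, which has no boundary, is good. In Sections 4 and 5 we work under the induction hypothesis

**(H)** $\ d\ge1$, and $S^F$ is good for every face $F\ne\{0\}$.

## 4. The absorbed process and uniqueness

**Lemma 4.** From each $x$ there is a unique absorbed RBM law $P_x$. This process satisfies (M1) and (M2′).

*Proof.* Fix $F\ne\{0\}$. Consider pairs $(Z,W)$ on one filtered space, where $W$ is a $d$-dimensional Brownian motion and $(Z,W^F)$ is an RBM in $S^F$ from a given point. We first show that there is exactly one law of such a pair.

Write $W=BW^F+W'$, with $B$ linear and $W'$ a degenerate Brownian motion independent of $W^F$. For existence, take $W'$ independent of $(Z,W^F)$.

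For uniqueness, let $h$ be deterministic, bounded and compactly supported. Change measure by the stochastic exponential $\mathcal E_h$ of $\int h\cdot dW'$. Then $W^F$ is still a Brownian motion for the filtration, so $(Z,W^F)$ is still an RBM and has the same law. Thus $E[\Psi(Z,W^F)\mathcal E_h]=E\Psi(Z,W^F)$ for bounded $\Psi$. The $\mathcal E_h$ are total in $L^2(\sigma(W'))$, so $W'$ is independent of $(Z,W^F)$. This determines the law.

Now let $x\ne0$ and $T_1=1\wedge\theta_{c_0|x|}$. By Lemma 1 and (5), with $F=F_x$, there is a solution up to $T_1$, and it is unique in law. Iterating gives existence and uniqueness up to $T_\infty=\lim T_k$.

By martingale convergence, $W$ has a limit at $T_\infty$ on $\{T_\infty<\infty\}$. By Lemma 2, so does $X$. On that event $|X_{T_{k+1}}-X_{T_k}|=c_0|X_{T_k}|$ for large $k$, so the limit of $X$ is $0$. Hence $T_\infty=\tau_0$. After this time we must set $X=0$ and continue $W$ as a Brownian motion, and doing so gives an absorbed RBM.

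Lemma 2 gives (M1), and Lemma 3 gives (M2′). ∎

By (M2′), if $0<r\le|x|$ and $\tau=r^2\wedge\theta_{r/2}\wedge\inf\{t:\delta(X_t)\ge pr\}$, then
$$P_x(\delta(X_\tau)\ge pr)\ge p.\tag{6}$$
In $S^\circ$ the process moves as Brownian motion. We therefore have the following support property.

**(S)** Let $O=S^\circ\cap\{r_1<|y|<r_2\}$ with $r_1<1/2$ and $r_2>3/2$, and let $B\subset O$ be a ball. The probability of entering $B$ by time 2, with the norm staying in $(r_1,r_2)$, is bounded below uniformly over starting points with $|x|=1$.

For $\lambda\ge0$, let $\mathcal H_\lambda(r)$ be the space of bounded Borel functions on $S\cap\{|x|\le r\}$ satisfying
$$u(x)=E_x[e^{-\lambda\sigma_r}u(X_{\sigma_r});\ \sigma_r<\infty].$$
By the strong Markov property, the same identity holds for every stopping time $\tau\le\sigma_r$.

**Lemma 5 (Harnack inequality).** There is $H$ such that $u(x)\le Hu(y)$ whenever $0\le u\in\mathcal H_\lambda(2r)$, $\lambda r^2\le1$ and $|x|=|y|=r$.

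*Proof.* Scale so that $|x|=|y|=1$, and fix $x_*\in S^\circ$ with $|x_*|=1$. In $S^\circ\cap\{|z|<2\}$, the mean value property shows that $u$ is a classical solution of $\mathcal Lu=\lambda u$.

Since $\delta$ is concave, $\delta((1-t)z+tx_*)\ge(1-t)\delta(z)+t\delta(x_*)$. So a point $z$ with $|z|\le3/2$ and $\delta(z)\ge\eta$, where $\eta\le1$, is joined to $x_*$ by a Harnack chain of $O(1+\log(1/\eta))$ balls. The interior Harnack inequality gives, for some $\gamma>0$,
$$c\eta^\gamma u(x_*)\le u(z)\le C\eta^{-\gamma}u(x_*).\tag{7}$$
By (6) with $r=1$ and (7), $u\ge cu(x_*)$ on the unit sphere.

For the upper bound, let $M(s)=\sup\{u(z):||z|-1|\le s\}$. By (6) and (7),
$$M(s)\le Cr^{-\gamma}u(x_*)+(1-p)M(s+r)\qquad\text{if }s+r\le1/2 .$$
Choose $a\in(0,1)$ with $(1-p)a^{-\gamma}<1$, and iterate with $r_k=(1-a)a^k/2$, $k\ge0$. Since $u$ is bounded, the remainder tends to zero, and
$$M(0)\le Cu(x_*)\sum_k(1-p)^kr_k^{-\gamma}\le C'u(x_*).\qquad∎$$

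**Lemma 6.** Estimate (1) holds. If $\alpha>0$, then $P_x(\tau_0>t)\to0$ as $x\to0$, for each $t>0$.

*Proof.* Let $a(K)$ and $A(K)$ be the infimum and supremum of $P_x(\sigma_K<\infty)$ over $|x|=1$. Both are nonincreasing, and $a>0$ by (S). By scaling and the strong Markov property, $a$ is supermultiplicative and $A$ is submultiplicative. Lemma 5 gives $A(K)\le Ha(K)$ for $K\ge2$. Fekete's lemma then yields $\alpha\in[0,\infty)$ with $a(K)\le K^{-\alpha}\le A(K)$. This gives (1).

Let $\alpha>0$, and choose $K\ge2$ with $HK^{-\alpha}\le1/2$. By (S) and scaling, from any point of $\{1\le|x|\le2\}$ the process enters $\{|x|<1/K\}$ by time 8 with probability at least $c$. It then never returns, with probability at least $1/2$. So the expected total time in $\{1\le|x|\le2\}$ is bounded uniformly in the starting point.

Scaling and summing, the expected time in $\{0<|x|\le r\}$ is at most $Cr^2$. Hence $P_x(\tau_0>t)\le H(|x|/r)^\alpha+Cr^2/t$. Let $x\to0$ and then $r\to0$. ∎

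For a local RBM from $0$ and $\varepsilon>0$, put $s_1=\sigma_\varepsilon$. Let $s_{j+1}$ be the first time $|X|=\varepsilon$ after the first zero of $X$ following $s_j$. By continuity, $s_j\to\infty$. Given the past at a finite $s_j$, the process up to its next zero has law $P_{X_{s_j}}$.

**Lemma 7.** From each point there is at most one RBM law.

*Proof.* Fix $\lambda>0$. Let $f\ge0$ be bounded and Borel, and let it vanish near $0$. Put
$$\mathcal Gf(x)=E_x\int_0^\infty e^{-\lambda t}f(X_t)\,dt ,$$
computed for the absorbed process. Then $\mathcal Gf\in\mathcal H_\lambda(r)$ for small $r$. Let $f_k=1_{\{|x|>1/k\}}$. By (S), $\mathcal Gf_1>0$ off the origin.

Let $m(r)$ and $M(r)$ be the infimum and supremum of $\mathcal Gf/\mathcal Gf_1$ on $\{|x|=r\}$. They are finite for small $r$, by Lemma 5. An element of $\mathcal H_\lambda(r)$ that is nonnegative on the sphere is nonnegative in the ball. So, as $r\downarrow0$, $m(r)$ increases and $M(r)$ decreases.

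Apply Lemma 5 to $\mathcal Gf-m(2r)\mathcal Gf_1\ge0$ and to $\mathcal Gf_1$. This gives
$$M(r)-m(2r)\le H^2\big(m(r)-m(2r)\big)\longrightarrow0 .$$
Thus $m$ and $M$ have a common limit $\ell(f)$, which depends only on the absorbed process.

Now take any RBM from $0$, and put $\mathcal Rf=E\int_0^\infty e^{-\lambda t}f(X_t)\,dt$. For small $\varepsilon$,
$$\mathcal Rf=E\sum_{j:\,s_j<\infty}e^{-\lambda s_j}\,\mathcal Gf(X_{s_j}),$$
and likewise for $f_1$. So $m(\varepsilon)\mathcal Rf_1\le\mathcal Rf\le M(\varepsilon)\mathcal Rf_1$, and therefore $\mathcal Rf=\ell(f)\,\mathcal Rf_1$.

By (R2), $\ell(f_k)\mathcal Rf_1=\mathcal Rf_k\uparrow1/\lambda$. This determines $\mathcal Rf_1$, and hence $\mathcal Rf$. From a general point $x$, the resolvent is $\mathcal Gf(x)+E_x[e^{-\lambda\tau_0}]\mathcal Rf$. So the one-dimensional marginals are determined, and with them the law of $X$.

Finally, let $\phi\in C_c(S^\circ)$. By (R1) with $F=S$, the integral $\int\phi(X)\,dW$ is the limit in probability of the sums $\sum\phi(X_{t_k})(X_{t_{k+1}}-X_{t_k})$. Letting $\phi\uparrow1_{S^\circ}$ and using (R2) recovers $W$. So the law of the pair is determined. ∎

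**Lemma 8.** Let $(X,W)$ be a local RBM from $0$. Consider either of two cases:

* $V_t=t$ and $\beta=2$;
* $d\ge2$, $V_t$ is the total variation of $X-W$ on $[0,t]$, and $\beta=1$.

If $\alpha\ge\beta$, then for each $r>0$ we have $V_{\sigma_r}=\infty$ a.s. on $\{\sigma_r<\infty\}$. In particular, if $\alpha\ge2$, every local RBM is an absorbed RBM.

*Proof.* We claim that, from $|x|=1$, with probability at least $c$ the functional $V$ increases by at least $c$ before $|X|$ leaves $(1/4,4)$. In the first case this follows from Lemma 2.

In the second case, fix $y\in F_1$ with $|y|=1$ and a small $\eta>0$. By (S), $X$ comes within $\eta$ of $y$ with probability bounded below. With a fixed positive probability, during the next unit of time $n_1\cdot W$ decreases by at least $2\eta$ while $\operatorname{osc}W\le3\eta$. Then $n_1\cdot(X-W)$ increases by at least $\eta$. By Lemma 2, $|X|$ stays in $(1/4,4)$. This proves the claim.

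Let $s_j'$ be the first exit of $|X|$ from $(\varepsilon/4,4\varepsilon)$ after $s_j$. Put $N_\varepsilon=E\sum_je^{-V_{s_j}}$, where all sums run over finite $s_j$. By the claim and scaling, for $\varepsilon\le1$,
$$c\,\varepsilon^\beta N_\varepsilon\le E\sum_j\big(e^{-V_{s_j}}-e^{-V_{s_j'}}\big).$$
As $\varepsilon=16^{-k}$ and $j$ vary, the intervals $[s_j,s_j')$ are disjoint. So the right sides sum to at most 1, and $\varepsilon^\beta N_\varepsilon\to0$ along this sequence. By (1),
$$E[e^{-V_{\sigma_r}};\ \sigma_r<\infty]\le H(\varepsilon/r)^\alpha N_\varepsilon\longrightarrow0 .\qquad∎$$

## 5. Scaling limits and existence

Let $\xi$ be a strong Markov process on a subset of $S$, with càdlàg paths in $S$ and bounded jumps. Let $w$ be a Lévy process whose future increments are independent of the past of $(\xi,w)$. Put $\xi^{(r)}_t=\xi_{r^2t}/r$, define $w^{(r)}$ likewise, and assume that $w^{(r)}$ converges to $(0,\Gamma)$-Brownian motion.

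A **scaling limit** is a limit in law $(X,W)$ of $(\xi^{(r_n)},w^{(r_n)})$, where $r_n\to\infty$ and the deterministic starting points $\xi_0^{(r_n)}$ converge. The independence of increments passes to the limit, so $W$ is a Brownian motion for the filtration of $(X,W)$.

Assume (M1). Cut time into successive **$r$-pieces**, each ending when $\xi$ has moved by $r$ or time $r^2$ has elapsed. There is $t_0>0$ such that, for large $r$, each piece lasts at least $t_0r^2$ with conditional probability at least $1/2$. Hence
$$\sup_xE_x\#\{r\text{-pieces starting before }Tr^2\}\le C_T.\tag{8}$$

**Lemma 9.** Under (M1), the sequences above are tight and their limits are continuous. If (M2′) also holds, every scaling limit spends zero time in $\partial S\setminus\{0\}$. If (M2) holds, it spends zero time in $\partial S$.

*Proof.* Estimate (8) gives compact containment. Condition (M1) and the strong Markov property give Aldous's criterion. The rescaled jumps tend to zero.

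Assume (M2′), and fix $t\ge0$ and $h>0$. Let $\phi\ge0$ be bounded and continuous, vanishing on $\{|x|\le\sqrt h\}$. The Markov property and (M2′) at scale $r_n\sqrt h$ give, for large $n$,
$$E\Big[\phi(\xi^{(r_n)}_t)\,\frac1h\int_t^{t+h}1\{\delta(\xi_s^{(r_n)})\ge p\sqrt h\}\,ds\Big]\ge p\,E\phi(\xi_t^{(r_n)}).$$
The functional on the left is bounded, and upper semicontinuous at continuous paths. Therefore
$$E\Big[\phi(X_t)\,\frac1h\int_t^{t+h}1_{S^\circ}(X_s)\,ds\Big]\ge p\,E\phi(X_t).$$

This is an inequality between finite measures on $\{|x|>\sqrt h\}$. So it holds for $\phi=1_{\partial S\cap\{|x|>\varepsilon\}}$ when $h<\varepsilon^2$. Integrate over $t\in[0,T]$ and let $h\to0$. By Lebesgue's differentiation theorem, the left side tends to $E\int_0^T\phi(X_t)1_{S^\circ}(X_t)\,dt=0$. Hence $E\int_0^T\phi(X_t)\,dt=0$.

Under (M2), the same argument applies with $\phi=1_{\partial S}$. ∎

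The next lemma controls time spent near the vertex. It replaces the explicit Lyapunov function used in [AB].

**Lemma 10.** Assume (M1) and (M2′). Assume also that every scaling limit is a local RBM, and that $\sup_xE_x\sigma_r<\infty$ for each $r$.

(a) Let $\beta>\alpha$, and let $0\le g\le1$ be Borel. Put
$$N(r)=\sup_xE_x\int_0^{\sigma_r}g(\xi_t)\,dt,\qquad e_L(r)=\sup_xE_x\int_0^{Lr^2}g(\xi_t)1\{|\xi_t|\ge r/L\}\,dt .$$
If $e_L(r)=O(r^\beta)$ as $r\to\infty$ for every $L$, then $N(r)=O(r^\beta)$. The same holds with $o$ in place of $O$.

(b) If $\alpha<2$, then $\xi$ satisfies (M2), and every scaling limit is an RBM.

*Proof.* (a) Choose $K>1$ with $q:=(2H)^{-1}(2K)^{-\alpha}>K^{-\beta}$. Put $\zeta=Lr^2\wedge\inf\{t:|\xi_t|<r/L\}$. We claim that, for some $L$,
$$P_x(\sigma_{Kr}\le\zeta)\ge q\qquad\text{for all }r\ge L\text{ and }|x|\ge r.\tag{9}$$

Otherwise (9) fails for $L=n$ at some $r_n\ge n$ and some $x_n$ with $r_n\le|x_n|<Kr_n$. A subsequence has a scaling limit, which is a local RBM with $1\le|X_0|\le K$. By (1), it reaches norm $2K$ before hitting $0$ with probability at least $2q$. So, for some $L_0$, with probability greater than $q$ its norm exceeds $K$ before time $L_0$, having stayed above $1/L_0$. This event is a neighbourhood of each continuous path in it. The portmanteau theorem gives a contradiction, and (9) follows.

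Run $\xi$ until $\sigma_r$, and then for a further time $\zeta\wedge\sigma_{Kr}$. The strong Markov property and (9) give
$$N(Kr)\le N(r)+e_L(r)+(1-q)N(Kr).$$
Since $N(Kr)<\infty$,
$$\frac{N(Kr)}{(Kr)^\beta}\le\frac1{qK^\beta}\Big(\frac{N(r)}{r^\beta}+\frac{e_L(r)}{r^\beta}\Big),\qquad\text{where }qK^\beta>1 .$$
Iterate along $r=LK^j$ and use that $N$ is nondecreasing.

(b) Take $g=1$ and $\beta=2$ in (a). This gives $\sup_xE_x\sigma_r\le Cr^2$ for large $r$. So $\sigma_r\le2Cr^2$ with probability at least $1/2$. Applying (M2′) at time $\sigma_r$ gives
$$E_x\int_0^{(2C+1)r^2}1\{\delta(\xi_t)\ge pr\}\,dt\ge pr^2/2\qquad\text{for all }x .$$
This is (M2) with a smaller $p$. Lemma 9 then gives (R2). ∎

**Lemma 11.** If (H) holds and $\alpha<2$, then $S$ is good.

*Proof.* Fix $x_*\in S^\circ$ with $|x_*|=2$. Let $\xi$ be the strong Markov process on $S\cap\{|x|>1\}$ that moves as the absorbed RBM, but jumps to $x_*$ whenever its norm reaches 1. The cycles from $x_*$ are i.i.d. with positive lengths, so the jumps do not accumulate. Let $w$ be the concatenated driving Brownian motion. We check the hypotheses of Lemma 10.

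On a time interval containing a jump, each continuous piece of $\xi$ has an endpoint of norm at most 2. So Lemma 2 gives $\operatorname{osc}\xi\le C(1+\operatorname{osc}w)$ on every interval. This proves (M1), and Lemma 3 gives (M2′).

Realize a scaling limit by almost sure convergence. Suppose $X$ stays in $U_F$, $F\ne\{0\}$, on a compact interval. Then, for large $n$, so does $\xi^{(r_n)}$, and it has no jumps there. So (R1) passes to the limit. By Lemma 9 the limit is a local RBM.

Fix $r$. By (S) and scaling, from any $x$ with $1<|x|<r$ the absorbed RBM reaches norm $r$ by time $2r^2$ with probability bounded below. With at least this probability, $\xi$ either reaches norm $r$ or jumps to $x_*$ by that time. From $x_*$ it reaches norm $r$ within unit time with positive probability, by moving outward near the ray through $x_*$. Hence $\sup_xE_x\sigma_r<\infty$.

By Lemma 10(b), all scaling limits are RBMs. By Lemma 9, there is one from every $x\in S$. Lemma 7 gives uniqueness. By upper semicontinuity, (M2) for $\xi$ gives $E\int_0^11\{\delta(X_t)\ge p\}\,dt\ge p$ for every scaling limit. By scale invariance, the RBM satisfies (M2). ∎

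### Proof of Theorem 1(a), (b), (d)

Induction on the dimension, using Lemmas 4, 6 and 11, proves (a) and the first assertion of (b). It also shows that the hypothesis of (a) implies (H).

Suppose instead that some $\alpha_F$ is defined and $\alpha_F\ge2$. Then $S^F$ satisfies (H). Fix $y$ in the relative interior of $F$, and $\eta>0$ with $S\cap\bar B(y,2\eta)\subset U_F$. By Lemma 2, there is $t>0$ such that any RBM moves by less than $\eta$ during $[0,t]$ with probability at least $3/4$.

Suppose an RBM starts sufficiently near $y$. Until $X$ leaves $B(y,2\eta)$, the process $X^F$ is an initial segment of a local RBM in $S^F$. By Lemmas 6 and 8, that local RBM is permanently at $0$ from time $t/2$ on, with probability at least $3/4$. So $X\in F$ throughout $[t/2,t]$ with probability at least $1/2$, contradicting (R2).

Thus no RBM starts near $y$. But any RBM visits $S^\circ$, where it moves as Brownian motion, so it enters every ball in $S^\circ$ with positive probability. Conditioning at that time would produce an RBM started near $y$. This proves (b).

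For (d), partition $[0,T]$ into intervals $\Delta_k$. Let $E_k$ be the event that $X$ meets $\partial S$ during $\Delta_k$. Off $E_k$, the increment of $X-W$ over $\Delta_k$ is zero. By Lemma 2 and two applications of Cauchy–Schwarz, the expected sum of squared increments of $X-W$ is at most
$$C\sum_k|\Delta_k|P(E_k)^{1/2}\le C\Big(T\,E\sum_k|\Delta_k|1_{E_k}\Big)^{1/2}.$$
This tends to zero with the mesh, because $\{t\le T:X_t\in\partial S\}$ is a compact null set.

Now let $d\geq2$, $\alpha\ge1$ and $X_0=0$. By (R2), $\sigma_r\downarrow0$ as $r\downarrow0$. So Lemma 8 gives:
$$X-W\text{ has infinite variation on every }[0,t],\ t>0,\text{ almost surely.}\tag{10}$$
A continuous semimartingale with zero quadratic variation has finite variation. So $X$ is not a semimartingale. These conclusions persist under Girsanov's transformation. ∎

## 6. Proof of Theorem 2

Construct $\xi$ from independent Poisson clocks $N_{I,z}$ of rates $q_I(z)$, and put $w=\sum_zzN_{\emptyset,z}$. The processes $\xi$ and $w$ have the same jumps while $\xi\in S^\circ$. Hence
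$$\xi_t-w_t=\xi_0+\int_0^tm_{\iota(\xi_s)}\,ds+M_t,\qquad d\operatorname{tr}\langle M\rangle_t\le C1_{\partial S}(\xi_t)\,dt,\tag{11}$$
where $M$ is a martingale.

Let $\mathcal N(I)$ be the set of nonempty $J\subset I$ such that $\alpha_{J'}<1$ whenever $J\subset J'\subset I$. Suppose $I\subsetneq[d]$, and $\emptyset\ne J\subset I$ is not in $\mathcal N(I)$. Then (2) gives $m_J\in D_{J'}\subset D_I$ for some $J'$. Thus
$$|\pi_Im_{\iota(x)}|\le C\,1\{\iota(x)\in\mathcal N(I)\}\qquad\text{for }x\in U_I,\ I\subsetneq[d].\tag{12}$$

We prove the following by induction on $d$.

**Claim.** The chain satisfies (M1) and (M2′), and its scaling limits are local RBMs. If $\alpha<2$, it satisfies (M2) and its scaling limits are RBMs. Moreover,
$$\sup_xE_x\int_0^{r^2}1\{\iota(\xi_t)=J\}\,dt=o(r)\qquad\text{for }J\in\mathcal N([d]).\tag{13}$$

The case $d=0$ is trivial. For $I\subsetneq[d]$, the $I$-chain inherits the hypotheses by projection, and its exponent is less than 2. So it satisfies (M1), (M2) and the analogue of (13) for $J\in\mathcal N(I)$.

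**Step 1: (M1) and (M2′).** Let $|x|\ge r$, and let $I$ index the face $F_x$. Before $\theta_{c_0r}$, the chain stays in $U_I$. Write
$$\xi_t-x=(\mathrm{Id}-\pi_I)(\xi_t-x)_I+\pi_I(\xi_t-x).$$
The first term is controlled by (M1) for the $I$-chain. The second is a martingale with bracket $O(t)$, plus a drift. By (12), and (13) for the $I$-chain, this drift has expected total variation $o(r)$ on $[0,r^2\wedge\theta_{c_0r}]$, uniformly in $x$. By Doob's inequality,
$$\lim_{t\downarrow0}\limsup_{r\to\infty}\sup_{|x|\ge r}P_x(\theta_{c_0r}\le tr^2)=0 .$$
For large $r$, a chain that moves by $4r$ from any starting point must move by at least $c_0r$ after time $\sigma_r$. So (M1) holds. Lemma 3 gives (M2′).

**Step 2: time on the faces in $\mathcal N(I)$.** For $I\subsetneq[d]$, let $K_{I,\varepsilon}=\{x\in S:x_j\ge\varepsilon\text{ for all }j\notin I\}$. We show that, for all $\varepsilon,T>0$ and $J\in\mathcal N(I)$,
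$$\sup_xE_x\int_0^{Tr^2}1\{\iota(\xi_t)=J,\ \xi_t/r\in K_{I,\varepsilon}\}\,dt=o(r).\tag{14}$$
Cut time into $(\varepsilon r/3)$-pieces. A piece can contribute only if it starts in $rK_{I,2\varepsilon/3}$. During such a piece $\xi_I$ is the $I$-chain, so the conditional expected contribution is $o(r)$, uniformly. Now (8) gives (14).

If $\iota(x)=J$ and $|x|\ge\varepsilon r$, then $x_j\ge\varepsilon r/\sqrt d$ for some $j\notin J$. Applying (14) with $I=[d]\setminus\{j\}$ gives
$$\sup_xE_x\int_0^{Tr^2}1\{\iota(\xi_t)=J,\ |\xi_t|\ge\varepsilon r\}\,dt=o(r)\qquad\text{for }J\in\mathcal N([d]).\tag{15}$$

**Step 3: identification of the limit.** Take a scaling limit along $r=r_n$. By Lemma 9, it spends zero time in $\partial S\setminus\{0\}$. For $I\subsetneq[d]$, consider
$$\int_0^t1_{K_{I,\varepsilon}}(\xi^{(r)}_{s-})\,d\big[\pi_I(\xi^{(r)}-w^{(r)})\big]_s .$$
By (11), (12) and (14), the expected total variation of its drift part on $[0,T]$ tends to zero.

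The expected bracket of its martingale part is at most $CE\int_0^T1_{K_{I,\varepsilon}\cap\partial S}(\xi^{(r)}_s)\,ds$. This also tends to zero, because $K_{I,\varepsilon}\cap\partial S$ is closed and the limit spends no time there. So the integral tends to zero in probability, locally uniformly.

Use Skorokhod's representation jointly for the processes and these integrals, with $\varepsilon$ rational. Suppose $X$ stays in $U_I$ on $[s,t]$. Then $\xi^{(r)}$ stays in a fixed $K_{I,\varepsilon}$ on $[s,t]$ for all large $r$. Hence $\pi_I(X-W)$ is constant there. This is (R1), so the limit is a local RBM.

Since $\xi$ has no finite closed set, $\sup_xE_x\sigma_r<\infty$. If $\alpha<2$, Lemma 10(b) gives (M2) and shows that the limit is an RBM.

**Step 4: proof of (13).** If $J\in\mathcal N([d])$, then $\alpha<1$. Apply Lemma 10(a) with $\beta=1$ and $g=1\{\iota(\cdot)=J\}$. By (15), $N(r)=o(r)$.

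In (13), times with $|\xi_t|\ge r$ contribute $o(r)$, again by (15). An $r$-piece that meets $\{|x|<r\}$ starts at norm less than $2r$, and ends by the next time the norm reaches $3r$. Each piece starting at norm less than $2r$ contributes at most $N(3r)=o(r)$ in conditional expectation. Now (8) proves (13), and the Claim follows.

By the Claim, Lemma 8 and uniqueness, $(\xi^{(r)},w^{(r)})$ converges to the driftless RBM if $\alpha<2$, and to the driftless absorbed RBM if $\alpha\ge2$. This proves the theorem when $q^n=nq$.

**Step 5: general rates.** Let $P^n$ and $P^n_0$ be the laws of the clocks on $[0,T]$ with rates $q^n$ and $nq$ respectively. Then
$$E^n_0\Big[\Big(\frac{dP^n}{dP_0^n}\Big)^2\Big]=\exp\Big(T\sum_{I,z:\,q_I(z)>0}\frac{(q_I^n(z)-nq_I(z))^2}{nq_I(z)}\Big)\le C_T .$$
Therefore
$$P^n(A)^2\le C_T\,P^n_0(A),\tag{16}$$
and for large $n$ the same holds with the two laws interchanged.

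By (16), $n^{-1/2}(X^n,\sum_zzN_{\emptyset,z})$ is tight under the rates $q^n$, with continuous limits. Also by (16), each limit law is absolutely continuous on $[0,T]$ with respect to the driftless limit. It therefore has the same almost sure path properties from Definition 1. Its second component is a $(b,\Gamma)$-Brownian motion for the joint filtration. Theorem 1 identifies the limit. ∎

## 7. Proof of Theorem 1(c)

**An RBM solves the submartingale problem.** Let $f$ be a test function, and put
$$A_t=f(X_t)-\int_0^t\mathcal Lf(X_s)\,ds-\int_0^t\nabla f(X_s)\cdot(dW_s-b\,ds).$$
It suffices to show that $A$ is locally nondecreasing.

Let $x\in\Sigma\cup S^\circ$ and $F=F(x)$. For $y\in S$ near $x$, the point $\pi_Fy$ lies in $F$, and the segment from $y$ to $\pi_Fy$ lies in $S$ near $x$. So $f=f\circ\pi_F$ near $x$. By (R1) and Itô's formula, $A$ is constant while $X$ is near $x$.

While $X\in U_{F_i}$, the process $n_i\cdot X$ is a one-dimensional RBM. By uniqueness, it is the Skorokhod reflection of $n_i\cdot W$. By (4), $dX=dW+v_i\,dY$, where $Y$ is nondecreasing and grows only on $F_i$. So $dA=v_i\cdot\nabla f(X)\,dY\ge0$.

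Countably many such neighbourhoods cover $S$, so $A$ is nondecreasing.

**The converse.** Let $\mathcal A$ be the algebra of $f\in C_c^\infty(\mathbb R^d)$ such that every $x\in S$ has a neighbourhood in $S$ on which $\nabla f\perp D_{F(x)}$. For $f\in\mathcal A$, both $f$ and $-f$ are test functions. Fix a smooth $\vartheta:\mathbb R\to[0,1]$ equal to 1 on $(-\infty,1]$ and to 0 on $[2,\infty)$.

*Step 1: for compact $K\subset U_F$ there is $0\le\chi\in\mathcal A$, equal to 1 near $K$, with $S\cap\operatorname{supp}\chi\subset U_F$.*

List the faces other than $S$ as $G_1,\dots,G_N$, in order of nonincreasing dimension. Put $\varepsilon_k=\varepsilon L^k$, where $L$ is a large constant. Define
$$\Phi_k(y)=y-\vartheta(|y^{G_k}|/\varepsilon_k)\,(y-\pi_{G_k}y),\qquad\Phi=\Phi_N\circ\dots\circ\Phi_1 .$$
The smooth map $\Phi_k$ moves points along $D_{G_k}$ by at most $C\varepsilon_k$. For large $L$, the maps $\Phi_1,\dots,\Phi_{k-1}$ together move points by at most $\varepsilon_k/4$.

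Given $x\in\partial S$, let $k$ be the largest index with $|x^{G_k}|\le\varepsilon_k/2$. Then
$$j\le k\ \text{ and }\ |x^{G_j}|\le3\varepsilon_k\quad\Longrightarrow\quad G_j\supset G_k.\tag{17}$$
Indeed, otherwise $G_j\cap G_k=G_l$ with $l>k$. Hoffman's error bound for linear inequalities [Ho] then gives, for large $L$,
$$|x^{G_l}|\le\operatorname{dist}(x,G_j\cap G_k)\le C(|x^{G_j}|+|x^{G_k}|)\le4C\varepsilon_k\le\varepsilon_l/2,$$
contrary to the choice of $k$.

Apply $\Phi_1,\dots,\Phi_k$ in turn to a point within $\varepsilon_k/4$ of $x$. By (17), each $\Phi_j$ with $j<k$ either fixes the current point or moves it along $D_{G_k}$. Then $\Phi_k$ acts as $\pi_{G_k}$. So $\Phi_k\circ\dots\circ\Phi_1=\pi_{G_k}$ near $x$.

Also, (17) applies to $G_j=F(x)$, so $D_{F(x)}\subset D_{G_k}$. Hence $\chi_0\circ\Phi\in\mathcal A$ for every $\chi_0\in C_c^\infty(\mathbb R^d)$. Take $\chi_0\geq0$ equal to 1 near $K$ and supported close to $K$, and then take $\varepsilon$ small.

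*Step 2: a solution satisfies (R2).*

Let $F=F_i$ and $\ell(x)=n_i\cdot x$, and take $\chi$ from Step 1. Define $g_\varepsilon$ by $g_\varepsilon''=\vartheta(\cdot/\varepsilon)$ and $g_\varepsilon(0)=g_\varepsilon'(0)=0$. Then $f_\varepsilon=\chi\,g_\varepsilon(\ell)$ is a test function. As $\varepsilon\to0$, we have $f_\varepsilon\to0$ uniformly on $S$, and
$$\mathcal Lf_\varepsilon\to\tfrac12(\nabla\ell\cdot\Gamma\nabla\ell)\,\chi1_F$$
boundedly and pointwise on $S$. The submartingale inequality gives $E\int_0^t(\chi1_F)(X_s)\,ds=0$. Since $X$ spends no time in $\Sigma$, (R2) follows.

*Step 3: construction of $W$, and (R1).*

For $f\in\mathcal A$, the process $M^f=f(X)-f(X_0)-\int\mathcal Lf(X)\,ds$ is a continuous martingale. Since $\mathcal A$ is an algebra, $d\langle M^f,M^g\rangle=(\nabla f\cdot\Gamma\nabla g)(X)\,dt$.

Take relatively compact open sets $O_k\uparrow S^\circ$ with $O_0=\emptyset$. Take $\psi_k\in C_c^\infty(S^\circ,\mathbb R^d)$ with $\psi_k(x)=x$ on $O_k$. Put
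$$B=\sum_k\int1_{O_k\setminus O_{k-1}}(X)\,dM^{\psi_k}.$$
By (R2), this orthogonal sum has bracket $\Gamma t$. So $W_t=B_t+bt$ is a $(b,\Gamma)$-Brownian motion. For $f\in\mathcal A$, the martingale $M^f-\int\nabla f(X)\cdot dB$ has zero bracket, so it vanishes.

Apply this to the components of $\chi(x)\pi_Fx$, with $\chi$ from Step 1. They belong to $\mathcal A$ because $D_{F(x)}\subset D_F$ for $x\in U_F$. We find that $\pi_F(X-W)$ is constant while $X$ stays in $K$. Exhausting $U_F$ by compact sets gives (R1). ∎

## 8. Proof of Theorem 3

A matrix $R$ is completely-$\mathcal S$ if and only if, for each principal submatrix $R_J$, there is $a>0$ with $a^TR_J>0$. In that case Taylor and Williams [TW] construct, from every $x$, a process $X=x+W+RY$ in the orthant. Here $Y$ is continuous, adapted and nondecreasing, and $Y_i$ grows only when $X_i=0$. This process satisfies (R1), and it satisfies (R2) by the occupation times formula.

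**Lemma 12.** Let $S=\mathbb R^d_+$ with $d\ge2$. Suppose all proper principal submatrices of $R$ are invertible and completely-$\mathcal S$. Then:

(i) $\alpha_I<1$ for $2\le|I|<d$.

(ii) Away from the origin, every local RBM satisfies $dX=dW+\sum_iv_i\,dY_i$, with $Y$ as above.

(iii) Replacing $\Sigma$ by $\{0\}$ in Definition 2 does not change the set of solutions.

*Proof.* For $I\subsetneq[d]$, the Taylor–Williams process with matrix $R_I$ is an RBM in $\mathbb R_+^I$ and a semimartingale. Theorem 1(b) and (d) give (i). They also show that it is the only RBM there, so (ii) follows from (4).

By (ii), the Itô argument of Section 7 applies to the enlarged class of test functions. Conversely, take a solution of the modified problem. Repeat Step 2 of Section 7 for each face $\emptyset\neq I\subsetneq[d]$, with $\ell(x)=a\cdot x_I$, where $a>0$ and $a^TR_I>0$. This shows that the solution spends no time in $\Sigma$. It therefore solves the original problem. ∎

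In the setting of Lemma 12, with $b=0$, we have two tests for the exponent.

**Lower bound.** Let $h$ be smooth and positive on $S\setminus\{0\}$, and homogeneous of degree $\beta>0$. If $\mathcal Lh\le0$, and $v_i\cdot\nabla h\le0$ on each $F_i$, then $\alpha\ge\beta$.

Indeed, $h(X)$ stopped on leaving $\{\varepsilon<|x|<K\}$ is a supermartingale. Letting $\varepsilon\to0$ gives $P_x(\sigma_K<\infty)\le CK^{-\beta}$ for $|x|=1$. Now use (1).

**Upper bound.** Let $h$ be a quadratic form, nonnegative on $S$. If $\mathcal Lh>0$, and $v_i\cdot\nabla h\ge0$ on each $F_i$, then $\alpha<2$.

Indeed, for $|x|=1$, the same stopping and (1) give
$$E_x[\sigma_K\wedge\tau_0]\le CK^2P_x(\sigma_K<\infty)\le CK^{2-\alpha}.$$
By Lemma 2, after $\sigma_{4^k}$ the norm stays in $(4^k/2,\,2\cdot4^k)$ for an expected time at least $c16^k$. Taking $K=4^N$ and using (1) again gives
$$\sum_{k=1}^{N-1}4^{k(2-\alpha)}\le C\,4^{N(2-\alpha)}\qquad\text{for all }N .$$
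This is impossible if $\alpha\ge2$.

**Proof of (a).** If $\rho(Q_I)<1$, then $R_I$ is invertible, and $a^T=\mathbf1^T(\mathrm{Id}-Q_I)^{-1}>0$ satisfies $a^TR_I>0$. So Lemma 12(i) gives (2). Arrivals rule out finite closed sets. Hence Theorem 2 applies.

Suppose $\rho(Q)\ge1$, and let $a\ge0$ be a left Perron vector of $Q$. Its support cannot be a proper subset $I$, since that would make $\rho(Q)$ an eigenvalue of $Q_I$. So $a>0$. Also $a\cdot v_i=(1-\rho(Q))\lambda_ia_i\le0$. The lower bound with $h(x)=a\cdot x$ gives $\alpha\ge1$.

**Proof of (b).** Take $I\subsetneq[d]$ minimal with $\rho(Q_I)\ge1$. Then $|I|\ge2$, part (a) applies to the $I$-chain, and $\alpha_I\ge1$. Choose $x$ with $\iota(x)=I$.

Suppose a subsequence has a continuous limit. By (16) with the laws interchanged, $\xi^{(r)}$, $r=\sqrt n$, is tight along this subsequence with continuous limits. Let $\tau$ be the first time that $\xi_j^{(r)}\le x_j/2$ for some $j\notin I$. There is $t>0$ with $P(\tau>t)\ge3/4$ for all large $r$ in the subsequence.

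Fix $j\notin I$. Before $\tau$, the drift of $\xi_j^{(r)}$ is at most $-cr1_{\partial S}(\xi^{(r)})$. Since $\xi_j^{(r)}\ge0$,
$$r\,E\int_0^{t\wedge\tau}1_{\partial S}(\xi^{(r)}_s)\,ds\le C .$$
By (11), on $[0,t\wedge\tau]$ the process $\xi^{(r)}-w^{(r)}$ is the sum of a process of bounded expected variation and a martingale that tends to zero.

Up to $\tau$, $\xi_I$ agrees with the $I$-chain driven by the same clocks. Let $(Z,W_I)$ be the scaling limit of that chain, so $Z_0=0$. By lower semicontinuity of total variation, $Z-W_I$ has finite variation on $[0,t]$ with probability at least $1/2$.

If $\alpha_I<2$, this contradicts (10). If $\alpha_I\ge2$, then $Z\equiv0$, and this contradicts the infinite variation of Brownian motion.

**Proof of (c).** Use the coordinates $y_j=x_j/\lambda_j$. In them, $v_i$ is a positive multiple of $e_i-\beta_i\mathbf1$. The matrix $Q$ is diagonally similar to $\tilde Q$, where $\tilde Q_{ji}=\beta_i/(1-\beta_i)$ for $j\ne i$. With $u_i=1-\beta_i>0$,
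$$(\tilde Q_Iu_I)_j=u_j+\sum_{i\in I}\beta_i-1,\qquad j\in I .$$
So $\rho(Q_I)<1$ if and only if $\sum_{i\in I}\beta_i<1$. This proves the two equivalences.

Assume (3), and let $h_0=\sum_{j<k}\beta_j\beta_ky_jy_k$. The covariance is diagonal, so $\mathcal Lh_0=0$ when $b=0$. On $F_i$,
$$(e_i-\beta_i\mathbf1)\cdot\nabla_yh_0=\beta_i\sum_{j\ne i}\beta_jy_j\Big(1-\sum_{k\ne j}\beta_k\Big)\ge c|y| .$$
For small $\varepsilon>0$, the upper bound applies to $h=h_0+\varepsilon|y|^2$. So $\alpha<2$.

**Proof of (d).** The proper principal submatrices of $Q$ are nilpotent, so (a) applies. Put
$$y_i=x_i+\tfrac18(x_1+x_2+x_3),\qquad u_i=1/y_i,\qquad h=(y_1y_2y_3)^{2/3}.$$
Then $h$ is positive on $S\setminus\{0\}$ and homogeneous of degree 2. The Gram matrix of the vectors $\nabla y_i$ is $\mathrm{Id}+g\mathbf1\mathbf1^T$, with $g=19/64$. Hence
$$\frac{\Delta h}h=\frac49\Big(|u|^2+g\Big(\sum_iu_i\Big)^2\Big)-\frac23(1+g)|u|^2\le\frac29(3g-1)|u|^2<0 .$$
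Also $\partial_ih=\frac23h\,(u_i+\frac18\sum_ku_k)$, and $u_i\le9u_j$ on $S\setminus\{0\}$ for all $i,j$. So $\partial_ih-9\partial_{i+1}h\le0$. The lower bound gives $\alpha\ge2$. The remaining assertions follow from Theorems 1 and 2. ∎
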